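\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Fourier coefficients in higher degree]{On the size of Fourier coefficients of Siegel cusp forms of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a Siegel cusp form of degree $n\ge2$, weight $k$ and arbitrary level, with Fourier coefficients $a(T)$. First, we prove that $a(T)\ll_{F,\eps}(\det T)^{\frac k2-\frac2{21}(n-1)+\eps}$ for every $T$. The saving over Hecke's exponent in the bound of B\"ocherer and Kohnen is about $\frac2{3n}$. Secondly, for $T$ with comparable successive minima we replace $\frac2{21}$ by $\frac{17}{168}$, and by $\frac{11}{96}$ if $T$ is also fundamental. Ikeda lifts show that a constant valid for all $n$, $F$ and $T$ cannot exceed $\frac18$. The main new tool is an induction on scales, in the spirit of Davenport's shrinking lemma, which bounds the Petersson norms of Fourier--Jacobi coefficients of matrix index.
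\end{abstract}

\maketitle

\section{Introduction}
Let $n\ge2$, $k$ and $N$ be positive integers, and let $\cN_n$ be the set of positive definite half-integral matrices of size $n$. A cusp form $F\in S_k(\Gamma_0^{(n)}(N))$ of degree $n$, weight $k$ and level $N$ can be written as
\[
F(Z)=\sum_{T\in\cN_n}a(T)e^{2\pi i\tr(TZ)} .
\]
Hecke's argument gives $a(T)\ll_F(\det T)^{k/2}$. A basic problem is to find the largest \emph{saving} $\delta$ for which
\begin{equation}\label{e:saving}
|a(T)|\ll_{F,\eps}(\det T)^{\frac k2-\delta+\eps}.
\end{equation}
Resnikoff and Salda\~na \cite{RS} conjectured that $\delta=\frac{n+1}4$ is admissible. This fails for certain lifts \cite{K04}, but one still expects a saving proportional to $n$. The savings in the literature that apply to all cusp forms tend to zero as $n$ grows.

Our starting point is the paper of Paul and Saha \cite{PS}. They obtain the sharp saving for forms of Saito--Kurokawa type, and point to the norms of Fourier--Jacobi coefficients as the key to progress for other forms. Here we study three questions in arbitrary degree and level:
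\begin{itemize}
\item the size of the Petersson norm of a Fourier--Jacobi coefficient of matrix index;
\item the size of the Fourier coefficients of a Jacobi form, uniformly in the index;
\item how close the resulting saving in \eqref{e:saving} is to the best possible.
\end{itemize}

\subsection{Main results on Fourier coefficients}
Our first theorem has no hypothesis on $F$ or $T$.

\begin{thm}\label{t:all}
Let $F\in S_k(\Gamma_0^{(n)}(N))$. For all $T\in\cN_n$ and $\eps>0$,
\[
|a(T)|\ll_{F,\eps}(\det T)^{\frac k2-\frac{2}{21}(n-1)+\eps}.
\]
\end{thm}

Fix $c>0$, and call $T$ \emph{balanced} if $\min T\ge c(\det T)^{1/n}$, so that its successive minima are comparable. Call $T$ \emph{fundamental} if $\det(2T)$ is divisible neither by $16$ nor by the square of an odd prime. This includes every $T$ for which $\pm\det(2T)$ is a fundamental discriminant.

\begin{thm}\label{t:bal}
Let $F\in S_k(\Gamma_0^{(n)}(N))$. With an implied constant that also depends on $c$, the bound \eqref{e:saving} holds
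\begin{enumerate}
\item with $\delta=\frac{17}{168}(n-1)$ for all balanced $T$;
\item with $\delta=\frac{11}{96}(n-1)$ for all balanced fundamental $T$.
\end{enumerate}
\end{thm}

For even $n$, no saving above $\frac{n+2}8$ is valid for all $F$ and $T$; see Proposition \ref{p:ikeda}. So Theorem \ref{t:all} has the right order of growth in $n$, and its constant is at least $\frac{16}{21}$ of the optimal one. We have not been able to reach $\frac18$.

We now compare these results with earlier work. In degree two and level one, Kitaoka \cite{Ki} obtained $\delta=\frac14$, Kohnen \cite{K92} obtained $\delta=\frac{13}{36}$, and Wang and Yi \cite{WY} have recently reached $\delta=\frac5{12}$. In degree three Breulmann \cite{Bre} obtained $\delta=\frac14$. We do not improve on these exponents. In general degree, after work of Fomenko \cite{Fo} and B\"ocherer--Raghavan \cite{BR}, B\"ocherer and Kohnen \cite{BK} proved \eqref{e:saving} for $N=1$ and $k>n+1$ with
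\[
\delta=\frac1{2n}+\Big(1-\frac1n\Big)\Big(4(n-1)+4\Big\lfloor\frac{n-1}2\Big\rfloor+\frac2{n+2}\Big)^{-1}\sim\frac2{3n}.
\]
See \cite{Bri} for smaller weights. Theorem \ref{t:all} is stronger for every $n\ge4$. Savings that grow with $n$ were obtained for Hecke eigenvalues by Duke, Howe and Li \cite{DHL}. For Ikeda lifts, Ikeda and Katsurada \cite{IK} deduce strong bounds from the explicit formula for the coefficients.

\subsection{Main result on Fourier--Jacobi coefficients}
For $1\le j\le n-1$ and $M\in\cN_j$, let $\phi_M$ be the Fourier--Jacobi coefficient of $F$ of index $M$. It is a Jacobi cusp form of degree $n-j$. For $0\le j\le n$ put
\begin{equation}\label{e:bj}
b_j=\sum_{i=1}^j\min\Big(i-1,\frac{n-i}2\Big).
\end{equation}

\begin{thm}\label{t:FJ}
For all $M\in\cN_j$ we have $\langle\phi_M,\phi_M\rangle\ll_{F,\eps}(\det M)^{k-b_j/j+\eps}$.
\end{thm}

For $n\ge3j-2$ the exponent is $k-\frac{j-1}2+\eps$. The trivial exponent is $k$, and the average order corresponds to $k-\frac{j+1}2$.

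\subsection{Methods}
As in \cite{K92,BK}, we view $a(T)$ as a coefficient of $\phi_M$, where $M$ is a corner of $T$. We bound the norm of $\phi_M$, and then bound $a(T)$ in terms of this norm. Those papers take $j=n-1$. For us both $j$ and $n-j$ are proportional to $n$.

The norm is treated in Section \ref{s:norm}. By the Rankin--Selberg method it is bounded by a weighted average, over all classes $T$, of the number of representations of $M$ by $T$. We show that only the classes with $\det T\ll\det M$ matter. Now take the longest vector of a representation. Either it is essentially determined by the other vectors, and we delete it; or the difference of two nearby choices is a shorter vector orthogonal to the others. Both operations lead to a smaller problem of the same kind. The second is modelled on Davenport's shrinking lemma \cite[Ch.~12]{Da}. The truncation is a kind of quantitative Sturm bound. Pollack \cite{Po} has combined such a bound with an induction on the determinant to prove polynomial growth of the coefficients of formal modular forms.

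The coefficients of $\phi_M$ are treated in Section \ref{s:jacobi}. We use the Hal\'asz--Montgomery inequality \cite[Ch.~1]{Mo} and the smallness of the matrix entries of a finite Weil representation. This takes the place of the Poincar\'e series and Gauss sums of \cite{BK}, and needs no condition on the weight. Section \ref{s:proofs} combines the two estimates.

\subsection{Notations}
We write $e(x)=e^{2\pi ix}$ and $T[V]=V^tTV$. For positive definite $S$, $\min S$ is the least value of $S[v]$ on non-zero integral vectors. Inequalities between symmetric matrices refer to the associated quadratic forms. \emph{Reduced} means Minkowski reduced. A reduced matrix has non-decreasing diagonal entries and is comparable to its diagonal part. An integral matrix is \emph{primitive} if its columns extend to a basis. Implied constants may depend on $F$ and on the small positive numbers $\eps$ and $\eta$. The value of $\eps$ may vary from line to line.

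Let $\Gamma_g=\Sp_{2g}(\Z)$. The lower blocks of $\gamma\in\Gamma_g$ are called $C$ and $D$, and $\Gamma_{g,\infty}$ is the subgroup with $C=0$. For $\tau=x+iy$ in the Siegel half-space $\HH_g$ put $d\mu=(\det y)^{-g-1}dx\,dy$ and $d^*y=(\det y)^{-(g+1)/2}dy$. On Siegel's fundamental domain $\cF_g$ the entries of $x$ lie in $[-\frac12,\frac12]$, $y$ is reduced, and $\det y\ge c_g$ for a constant $c_g>0$.

\section{Preliminaries}

\subsection{Passing to full level}
Let $\Gamma_n(N)$ be the principal congruence subgroup. The vector $\mathbf F=(F|_k\gamma)_{\gamma\in\Gamma_n(N)\backslash\Gamma_n}$ satisfies $\mathbf F|_k\gamma=\varrho(\gamma)\mathbf F$ for $\gamma\in\Gamma_n$, where $\varrho$ is a unitary representation trivial on $\Gamma_n(N)$. Its Fourier coefficients $\mathbf a(T)$ are indexed by $\cT_n=N^{-1}\cN_n$. We shall bound
\[
A(T)=\|\mathbf a(T)\|^2(\det T)^{-k}.
\]
This depends only on the $\GL_n(\Z)$-class of $T$, and $|a(T)|^2\le A(T)(\det T)^k$. The symbol $\sum_{[T]}$ denotes a sum over the classes in $\cT_n$, each weighted by the reciprocal of the order of its automorphism group.

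\subsection{The theta decomposition}\label{s:theta}
Let $n=j+g$ with $g\ge1$, and let $M\in\cT_j$. Put $G=2N^2M$, which is an even integral matrix, and
\[
\cA=\Z^j/G\Z^j,\qquad \cA^g=\Z^{j\times g}/G\Z^{j\times g},\qquad \kappa=k-\tfrac j2 .
\]
The matrices in $\cT_n$ with upper left corner $M$ are
\begin{equation}\label{e:block}
T=\begin{pmatrix}M&r/2N\\ r^t/2N&S+\frac12G^{-1}[r]\end{pmatrix},\qquad r\in\Z^{j\times g}.
\end{equation}
Here $S>0$ is the Schur complement of $M$, so $\det T=\det M\det S$. The substitution $\left(\begin{smallmatrix}1&N\lambda\\0&1\end{smallmatrix}\right)$ with $\lambda\in\Z^{j\times g}$ replaces $r$ by $r+G\lambda$ and fixes $S$ and $\mathbf a(T)$. So we may write $\mathbf a(T)=\mathbf c(S,R)$, where $R\in\cA^g$ is the class of $r$. The $M$-th Fourier--Jacobi coefficient of $\mathbf F$, evaluated at $(\tau,Nz)$, is therefore $\sum_Rh_R(\tau)\vartheta_R(\tau,z)$, where
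\[
h_R(\tau)=\sum_{S>0}\mathbf c(S,R)e(\tr S\tau),\qquad
\vartheta_R(\tau,z)=\sum_{r\in R}e\big(\tr(\tfrac12G^{-1}[r]\tau+r^tz)\big).
\]

We recall two classical facts; see \cite[\S3]{Zi}. For fixed $\tau$ the $\vartheta_R$ are orthogonal on the torus in $z$, and their squared norm is a constant times $(\det G)^{-g/2}(\det y)^{-j/2}$. For $\gamma\in\Gamma_g$,
\begin{equation}\label{e:theta}
\vartheta_R\big(\gamma\tau,z(C\tau+D)^{-1}\big)=\det(C\tau+D)^{\frac j2}\,e\big(\tfrac12\tr(G[z](C\tau+D)^{-1}C)\big)\sum_{R'}u(\gamma)_{R,R'}\vartheta_{R'}(\tau,z),
\end{equation}
where the matrices $u(\gamma)$ are unitary and are multiplicative up to sign. Hence $h=(h_R)_R$ satisfies
\[
h(\gamma\tau)=\det(C\tau+D)^\kappa\rho(\gamma)h(\tau),\qquad \rho(\gamma)=\overline{u(\gamma)}\otimes\varrho(\gamma),
\]
with $\Gamma_g$ embedded in $\Gamma_n$ in the usual way. All the matrices $S$ are positive definite and have bounded denominators, so $h$ decays exponentially on $\cF_g$. We put
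\[
\langle h,h\rangle=\int_{\cF_g}\|h(\tau)\|^2(\det y)^\kappa\,d\mu .
\]
For $M\in\cN_j$, orthogonality gives
\begin{equation}\label{e:phih}
\langle\phi_M,\phi_M\rangle\ll(\det M)^{-g/2}\langle h,h\rangle .
\end{equation}
We allow $j=0$, in which case $h=\mathbf F$ and $\det M=1$.

\begin{lem}\label{l:weil}
Let $\gamma\in\Gamma_g$, and let $e_1,\dots,e_m$ be the non-zero elementary divisors of $C$. Every entry of $u(\gamma)$ has absolute value at most
\[
\omega(\gamma):=\prod_{i=1}^m\#(e_i\cA)^{-1/2}.
\]
\end{lem}

\begin{proof}
Let $w\in\Z^{j\times g}$ and $\lambda=wC$. Replace $z$ by $z+G^{-1}w(C\tau+D)$ in \eqref{e:theta}, and put $\chi=e(\tr(\frac12G^{-1}[\lambda]\tau+\lambda^tz))$. Up to constants of modulus one, the left side is unchanged, the exponential on the right is multiplied by $\chi$, and $\vartheta_{R'}$ becomes $\chi^{-1}\vartheta_{R'+\lambda}$. The theta functions are linearly independent, so $|u(\gamma)_{R,R'+wC}|=|u(\gamma)_{R,R'}|$. Thus each absolute value in a row of the unitary matrix $u(\gamma)$ is repeated at least $\#(\cA^gC)=\prod_i\#(e_i\cA)$ times.
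\end{proof}

\subsection{Eisenstein series}
We use the following standard facts; see \cite[\S5]{Kl} and \cite{Ma}.
\begin{enumerate}
\item[(E1)] For $s>\frac{g+1}2$ the series $E(\tau,s)=\sum_{\Gamma_{g,\infty}\backslash\Gamma_g}(\det\operatorname{Im}\gamma\tau)^s$ converges, and $E(\tau,s)\asymp(\det y)^s$ on $\cF_g$.
\item[(E2)] The cosets in $\Gamma_{g,\infty}\backslash\Gamma_g$ with $C$ of rank $m\ge1$ correspond to pairs $(Q,\xi)$. Here $Q$ runs over representatives of the primitive $g\times m$ matrices modulo $\GL_m(\Z)$, and $\xi\in\Sym_m(\Q)$. The non-zero elementary divisors $e_m\mid\dots\mid e_1$ of $C$ are the denominators of the elementary divisors of $\xi$, and
\[
|\det(C\tau+D)|=e_1\cdots e_m\,|\det(\tau[Q]+\xi)| .
\]
\item[(E3)] The sum $\sum_Q\det(Q^tQ)^{-s}$ converges for $s>\frac g2$. For $\sigma>m$ and $y>0$ of size $m$, the integral $\int_{\Sym_m(\R)}|\det(x+iy)|^{-\sigma}dx$ is a finite constant times $(\det y)^{\frac{m+1}2-\sigma}$.
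\end{enumerate}

\begin{lem}\label{l:count}
The number of $\xi\in\Sym_m(\Q)/\Sym_m(\Z)$ with given denominators $e_m\mid\dots\mid e_1$ is $\ll\prod_ie_i^{m+1-i+\eps}$.
\end{lem}

\begin{proof}
Let $H=\bigoplus_i\Z/e_i\Z$. The class of $\xi$ is determined by the lattice $\Lambda=\{v\in\Z^m:\xi v\in\Z^m\}$ and a symmetric $\Q/\Z$-valued bilinear form on $\Z^m/\Lambda\cong H$. There are $\prod e_i^i$ such forms, and at most $(\#H)^m/\#\operatorname{Aut}H$ such lattices. Finally
\[
\#\operatorname{Aut}H\ge\#\operatorname{End}H\prod_{p\mid e_1}(1-p^{-1})^m\gg\prod_ie_i^{2i-1-\eps}.\qedhere
\]
\end{proof}

\section{Petersson norms of Fourier--Jacobi coefficients}\label{s:norm}
In this section we prove Theorem \ref{t:FJ}. Throughout, $0\le j\le n-1$ and $\eta>0$ is fixed.

\subsection{Truncating a Rankin--Selberg series}
Let $r^*(T,M)$ be the number of primitive $V\in\Z^{n\times j}$ with $T[V]=M$. For a function $f\ge0$ on $(0,\infty)$ put
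\[
\cD(M;f)=\sum_{[T]}A(T)\,r^*(T,M)\Big(\frac{\det T}{\det M}\Big)^{\frac j2-\eta}f\Big(\frac{\det T}{\det M}\Big),\qquad \cD(M)=\cD(M;1).
\]

\begin{lem}\label{l:trunc}
The series $\cD(M)$ converges. There is a constant $K$ such that, uniformly in $M\in\cT_j$,
\[
\langle h,h\rangle\ll(\det M)^k\,\cD(M)\qquad\text{and}\qquad\cD(M)\ll\cD(M;\mathbf 1_{(0,K]}).
\]
\end{lem}

\begin{proof}
We may assume $h\ne0$. For $t\ge0$ let $J(t)$ be the integral of $\|h(\tau)\|^2(\det y)^{\kappa+\frac{g+1}2+\eta}d\mu$ over $x$ modulo $1$ and reduced $y$ with $\det y\ge t$. By Parseval's identity,
\[
J(t)=\int_{y\text{ reduced},\ \det y\ge t}\ \sum_{S,R}\|\mathbf c(S,R)\|^2e^{-4\pi\tr(Sy)}(\det y)^{\kappa+\eta}\,d^*y .
\]
Let $\mathcal G\subset\GL_n(\Z)$ be the group fixing the first $j$ standard basis vectors. The pairs $(S,R)$ are the orbits of the matrices \eqref{e:block} under the normal subgroup $\{\left(\begin{smallmatrix}1&N\lambda\\0&1\end{smallmatrix}\right)\}$ of $\mathcal G$, which acts freely. The quotient group is an extension of $\GL_g(\Z)$ by a group of order $N^{jg}$. The $\mathcal G$-orbits of the matrices \eqref{e:block} correspond, with their stabilizers, to the $\GL_n(\Z)$-orbits of pairs $(T,V)$ with $V$ primitive and $T[V]=M$. Unfolding the integral in $y$ therefore gives
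\begin{equation}\label{e:J}
J(t)=2N^{jg}(\det M)^k\,\cD\big(M;\,v\mapsto\psi(tv)\big),\qquad
\psi(v)=\int_{y>0,\ \det y\ge v}e^{-4\pi\tr y}(\det y)^{\kappa+\eta}d^*y .
\end{equation}

On the other hand,
\[
J(0)=\int_{\cF_g}\|h(\tau)\|^2(\det y)^\kappa E\big(\tau,\tfrac{g+1}2+\eta\big)\,d\mu .
\]
By (E1) and the decay of $h$ this is finite, so $\psi(0)$ and $\cD(M)$ are finite. Also by (E1),
\[
\langle h,h\rangle\ll J(0)\le C_0J(c_g),
\]
where $C_0$ depends only on $g$ and $\eta$. The first inequality and \eqref{e:J} give the first assertion. The function $\psi$ is independent of $M$ and decreases to $0$. Choose $K$ with $C_0\psi(c_gK)\le\frac12\psi(0)$. The second inequality and \eqref{e:J} then give
\[
\cD(M)\le C_0\,\cD(M;\mathbf 1_{(0,K]})+\tfrac12\cD(M).\qedhere
\]
\end{proof}

\subsection{Induction on scales}
Let $\mathbf X=(X_1,\dots,X_j)$ be positive numbers, with product $\Pi$, and let $B$ be a real symmetric matrix of size $j$. Let $\nu(T;\mathbf X,B)$ count the linearly independent $j$-tuples $v_1,\dots,v_j\in\Z^n$ with
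\[
T[v_a]\le X_a\quad\text{for all }a,\qquad v_a^tTv_b=B_{ab}\quad\text{for all }a\ne b .
\]
The tuples need not be primitive. Define
\[
\cZ(\mathbf X)=\sup_B\ \sum_{[T]}A(T)(\det T)^{\frac j2-\eta}\,\nu(T;\mathbf X,B).
\]
This is symmetric in the $X_a$, and it vanishes if some $X_a<1/N$. For $j=0$ it is a finite constant, by Lemma \ref{l:trunc}.

\begin{lem}\label{l:rec}
Let $j\ge1$ and $\mathbf X'=(X_1,\dots,X_{j-1})$. There is a constant $C_1$ such that, for all $\mathbf X$ and all $L\ge1$,
\[
\cZ(\mathbf X)\le C_1L^{\frac{n-j+1}2}\Big(\Pi^{1/2}\cZ(\mathbf X')+\cZ(\mathbf X',X_j/L)\Big).
\]
\end{lem}

\begin{proof}
Fix $B$, and fix representatives $H$ for the non-singular integral matrices of size $j$ modulo left multiplication by $\GL_j(\Z)$. Every $V=(v_1,\dots,v_j)$ of rank $j$ is uniquely of the form $V_0H$ with $V_0$ primitive. The conditions on $V$ involve only $T[V]=M[H]$, where $M=T[V_0]$. Hence the sum defining $\cZ(\mathbf X)$ equals
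\[
\sum_{(M,H)}(\det M)^{\frac j2-\eta}\,\cD(M),
\]
taken over the pairs for which $M[H]$ satisfies these conditions. For such pairs $\det M\le\det M[H]\le\Pi$, by Hadamard's inequality. By Lemma \ref{l:trunc}, we may therefore restrict the sum over $[T]$ to
\begin{equation}\label{e:range}
\det T\le K\Pi,
\end{equation}
at the cost of a constant factor.

Now fix $T$ and $v_1,\dots,v_{j-1}$, and measure lengths with $T$. The admissible vectors $v_j$ lie in an affine subspace of dimension $n-j+1$ and have length at most $X_j^{1/2}$. So they can be divided into $O_n(L^{(n-j+1)/2})$ sets of diameter at most $(X_j/L)^{1/2}$. Subtracting one element of such a set from the others, we see that its cardinality is at most
\[
1+\#\{w\in\Z^n\setminus\{0\}:\ T[w]\le X_j/L,\ \ v_a^tTw=0\text{ for }a<j\}.
\]
Each such $w$ is linearly independent of $v_1,\dots,v_{j-1}$, since $T$ is definite. Summing over $v_1,\dots,v_{j-1}$ gives
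\[
\nu(T;\mathbf X,B)\ll_n L^{\frac{n-j+1}2}\Big(\nu(T;\mathbf X',B')+\nu\big(T;(\mathbf X',X_j/L),B'\oplus0\big)\Big),
\]
where $B'$ is the upper left corner of $B$ of size $j-1$. It remains to sum over $[T]$. In the first term we use $(\det T)^{j/2}\le(K\Pi)^{1/2}(\det T)^{(j-1)/2}$, which follows from \eqref{e:range}.
\end{proof}

\begin{prop}\label{p:norm}
Let $1\le j\le n-1$ and $\alpha_j=\frac n2-\frac{b_j}j$. Then $\cZ(\mathbf X)\ll\Pi^{\alpha_j+\eps}$. Consequently, for all $M\in\cT_j$,
\begin{equation}\label{e:norm}
\langle h,h\rangle\ll(\det M)^{k+\frac g2-\frac{b_j}j+\eps}.
\end{equation}
\end{prop}

\begin{proof}
From \eqref{e:bj} we have $b_j\le\frac{j(j-1)}2$ and $b_j\le b_{j-1}+\frac{n-j}2$. With $\alpha_0=0$, these inequalities say that
\begin{equation}\label{e:alpha}
\alpha_j\ge\frac{n-j+1}2,\qquad\alpha_j\ge\frac12+\frac{j-1}j\,\alpha_{j-1}.
\end{equation}
Fix $\eps$ and argue by induction on $j$, starting from $j=0$. We may assume that all $X_a\ge1/N$ and that $X_j$ is the largest. Then $X_1\cdots X_{j-1}\le\Pi^{(j-1)/j}$. The induction hypothesis and \eqref{e:alpha} give $\Pi^{1/2}\cZ(\mathbf X')\ll\Pi^{\alpha_j+\eps}$.

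Choose a constant $L\ge2$ with $L^\eps\ge2C_1$, and write $\cZ^*(\mathbf X)=\cZ(\mathbf X)(X_1\cdots X_j)^{-\alpha_j-\eps}$. Lemma \ref{l:rec} and \eqref{e:alpha} give
\[
\cZ^*(\mathbf X)\le O(1)+\tfrac12\cZ^*(\mathbf X',X_j/L).
\]
We iterate this, always dividing the largest entry by $L$. After finitely many steps some entry is below $1/N$ and the last term vanishes. So $\cZ^*$ is bounded.

For \eqref{e:norm}, note that $\cD(M)$ depends only on the class of $M$. If $M$ is reduced, then
\[
(\det M)^{\frac j2-\eta}\cD(M)\le\cZ(M_{11},\dots,M_{jj})\ll(\det M)^{\alpha_j+\eps}.
\]
Now apply Lemma \ref{l:trunc} with $\eta=\eps$.
\end{proof}

Theorem \ref{t:FJ} follows from \eqref{e:norm} and \eqref{e:phih}. \qed

\section{Fourier coefficients of Jacobi forms of large index}\label{s:jacobi}

\subsection{A bound uniform in the index}
We keep the notation of Section \ref{s:theta}, with $j,g\ge1$. The aim of this section is the following estimate.

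\begin{prop}\label{p:jacobi}
Let $T$ be as in \eqref{e:block}, and suppose that $X:=\min\big((\det M)^{1/j},\min S\big)\gg1$. Put $\Xi=X^{-g}\det S$. Then
\[
\|\mathbf a(T)\|^2\ll(\det T)^\eps(\det S)^\kappa\,\Xi^{\frac{g-1}2}X^{-\theta}\langle h,h\rangle,\qquad\text{where}\quad\theta=\sum_{i=1}^g\min\Big(i,\frac j2\Big).
\]
If $j\le g+1$ and $\cA$ has an element of order $\gg\det M$, the same bound holds with $\theta=\frac{gj}2$.
\end{prop}

\subsection{Reduction to a counting problem}
Let $\cR\subset\HH_g$ be the set where the entries of $x$ lie in $[0,1)$ and $S^{-1}\le y\le2S^{-1}$. Then $\mu(\cR)\asymp(\det S)^{(g+1)/2}$. We have $\mathbf a(T)=\mathbf c(S,R)$, and $\|h_R(\tau)\|$ has period $1$ in $x$. So Fourier inversion gives
\[
\|\mathbf a(T)\|(\det S)^{-\kappa/2}\mu(\cR)\ll\int_\cR\|h_R(\tau)\|(\det y)^{\kappa/2}d\mu
=\frac12\int_{\cF_g}\ \sum_{\gamma\in\Gamma_g,\ \gamma\tau\in\cR}\|P_\gamma h(\tau)\|(\det y)^{\kappa/2}d\mu .
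\]
Here $P_\gamma=\rho(\gamma)^{-1}P\rho(\gamma)$, and $P$ is the orthogonal projection onto the component indexed by $R$. The sum is finite, because $\cR$ is relatively compact.

Choose unit vectors $w_\gamma$ in the range of $P_\gamma$ whose inner product with $h(\tau)$ is $\|P_\gamma h(\tau)\|$. By Lemma \ref{l:weil}, the inner product of $w_\gamma$ and $w_{\gamma'}$ has modulus at most $\|P\rho(\gamma'\gamma^{-1})P\|\le\omega(\gamma'\gamma^{-1})$. Hence
\[
\Big(\sum_\gamma\|P_\gamma h(\tau)\|\Big)^2\le\|h(\tau)\|^2\Big\|\sum_\gamma w_\gamma\Big\|^2\le\|h(\tau)\|^2\sum_{\gamma,\gamma'}\omega(\gamma'\gamma^{-1}).
\]
We apply the Cauchy--Schwarz inequality on $\cF_g$ and unfold the sum over $\gamma$. This gives
\begin{equation}\label{e:HM}
\|\mathbf a(T)\|^2(\det S)^{-\kappa}\ll\frac{\langle h,h\rangle}{\mu(\cR)^2}\int_\cR\ \sum_{\gamma\in\Gamma_g,\ \gamma\tau\in\cR}\omega(\gamma)\,d\mu .
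\end{equation}

The weight $\omega$ is constant on each coset $\Gamma_{g,\infty}\gamma$. For fixed $\tau$, the number of elements of a coset that send $\tau$ into $\cR$ is at most $\#\{U\in\GL_g(\Z):S[U]\le2S\}$. To estimate this number we may take $S$ reduced, with diagonal entries $X\le s_1\le\dots\le s_g$. Then $U_{ab}\ll(s_b/s_a)^{1/2}$, so the number is
\[
\ll\prod_{a<b}(s_b/s_a)^{1/2}\ll\Xi^{\frac{g-1}2}.
\]
Moreover $|\det(C\tau+D)|\ll1$ when $\tau$ and $\gamma\tau$ both lie in $\cR$. For $0\le m\le g$ put
\[
I_m(y)=\int_{x\bmod1}\ \sum_{\substack{\gamma\in\Gamma_{g,\infty}\backslash\Gamma_g\\ \operatorname{rank}C=m}}\omega(\gamma)\,|\det(C\tau+D)|^{-\sigma_m}dx,\qquad\sigma_m=\frac{g+m}2+1+\eta .
\]
By \eqref{e:HM}, Proposition \ref{p:jacobi} will follow if we show, for $\eta$ small in terms of $\eps$, that
\begin{equation}\label{e:goal}
I_m(y)\ll(\det T)^\eps(\det S)^{\frac{g+1}2}X^{-\theta}\qquad\text{for }y\ge S^{-1}.
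\end{equation}

\subsection{The sum over cosets}
Since $\theta\le\frac{g(g+1)}2$ and $\det S\gg X^g$, the bound \eqref{e:goal} holds for $I_0=1$. Let $m\ge1$ and $l=g-m$. For primitive $Q$, the map $x\mapsto x[Q]$ is a surjective homomorphism of tori. So (E2), (E3) and Lemma \ref{l:count} give
\begin{equation}\label{e:Im}
I_m(y)\ll\sum_Q(\det y[Q])^{-\frac{g+1}2-\eta}\ \prod_{i=1}^m\Sigma_i,\qquad
\Sigma_i=\sum_{e\ge1}e^{-i-\frac l2-\frac\eta2}\,\#(e\cA)^{-1/2}.
\end{equation}

Let the columns of $Q'$ be a basis of the rank $l$ lattice $\{v\in\Z^g:Q^tv=0\}$. By Jacobi's identity for complementary minors,
\[
\det y[Q]\ge\det\big(S^{-1}[Q]\big)=\frac{\det S[Q']}{\det S}.
\]
In the resulting sum over $Q'$ we may take $S$ reduced, so that $\det S[Q']\gg X^l\det(Q'^tQ')$. By (E3),
\begin{equation}\label{e:Q}
\sum_Q(\det y[Q])^{-\frac{g+1}2-\eta}\ll(\det S)^{\frac{g+1}2+\eta}X^{-\frac{l(g+1)}2}.
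\end{equation}

Next, $e\cA=f\cA$ for $f=\gcd(e,\#\cA)$. Therefore
\begin{equation}\label{e:Sigma}
\Sigma_i\ll\sum_{f\mid\#\cA}f^{-i-\frac l2}\,\#(f\cA)^{-1/2}.
\end{equation}
The group $\cA$ has $j$ generators and order at least $X^j$, so $\#(f\cA)\ge\max(1,X/f)^j$. By the divisor bound,
\[
\Sigma_i\ll(\det M)^\eps X^{-\min(i+\frac l2,\frac j2)}.
\]
The total power of $X$ saved in \eqref{e:Im} is thus
\[
\frac{l(g+1)}2+\sum_{i=1}^m\min\Big(i+\frac l2,\frac j2\Big)\ \ge\ \frac{l(l+1)}2+\sum_{i=1}^m\min\Big(i+l,\frac j2\Big)\ \ge\ \sum_{i=1}^g\min\Big(i,\frac j2\Big).
\]
This proves \eqref{e:goal} in the general case.

If $\cA$ has an element of order $\gg\det M$, then $\#(f\cA)\gg X^j/f$, and \eqref{e:Sigma} gives $\Sigma_i\ll(\det M)^\eps X^{-j/2}$. The power saved is now $\frac{l(g+1)}2+\frac{mj}2$, which is at least $\frac{gj}2$ when $j\le g+1$. This completes the proof of Proposition \ref{p:jacobi}. \qed

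\section{Bounds for Fourier coefficients of Siegel cusp forms}\label{s:proofs}
Combining Propositions \ref{p:norm} and \ref{p:jacobi}, we obtain, in the notation of the latter,
\begin{equation}\label{e:master}
A(T)\ll(\det T)^\eps(\det M)^{\frac g2-\frac{b_j}j}\,X^{-\frac{jg}2-\theta}\ \Xi^{-\frac{j-g+1}2}.
\end{equation}
We also need the inequality
\begin{equation}\label{e:blower}
b_j\ge b_n-\frac{g(g-1)}4\ge\frac{n(n-2)}6-\frac{g(g-1)}4 .
\end{equation}
The first step is clear from \eqref{e:bj}. For the second, note that
\[
b_n=\frac{n(n-1)}4-\max_{0\le m\le n}\frac{m(2n+1-3m)}4\ge\frac{n(n-2)}6-\frac1{48}
\]
and that $6b_n$ is an integer.

\subsection{Arbitrary matrices}
\begin{proof}[Proof of Theorem \ref{t:all}]
We may assume that $T$ is reduced, with diagonal entries $1\le t_1\le\dots\le t_n$. Then $\det M\asymp t_1\cdots t_j$, and $S$ is comparable to $\operatorname{diag}(t_{j+1},\dots,t_n)$. Hence $X\asymp(\det M)^{1/j}\gg1$, $\Xi\gg1$ and $\det T\asymp X^n\Xi$. So \eqref{e:master} reads
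\begin{equation}\label{e:reduced}
A(T)\ll(\det T)^\eps X^{-b_j-\theta}\,\Xi^{-\frac{j-g+1}2}.
\end{equation}
Thus \eqref{e:saving} holds for all $T$ with
\[
2\delta=\min\Big(\frac{b_j+\theta}n,\ \frac{j-g+1}2\Big).
\]
For $n\le10$ we get the following values, each larger than $\frac2{21}(n-1)$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccccc}
n&2&3&4&5&6&7&8&9&10\\\hline
g&1&1&1&2&2&2&3&3&3\\
\delta&\frac18&\frac14&\frac5{16}&\frac9{20}&\frac{13}{24}&\frac{17}{28}&\frac34&\frac56&\frac9{10}
\end{array}
\]

For $n\ge11$ take $g=\min(\lfloor\frac n3\rfloor,\lfloor\frac{13n+29}{42}\rfloor)$. Then $\frac{j-g+1}2\ge\frac4{21}(n-1)$. Since $j\ge2g$ we have $\theta=\frac{g(g+1)}2$, and \eqref{e:blower} gives
\[
b_j+\theta\ge\frac{n(n-2)}6+\frac{g(g+3)}4 .
\]
Either $g\ge\frac{n-2}3$ or $g\ge\frac{13n-12}{42}$. Accordingly, the right side exceeds $\frac4{21}n(n-1)$ by at least
\[
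\frac{n^2-n-98}{252}\qquad\text{or}\qquad\frac{n^2+318n-1368}{7056}.
\]
Both numbers are positive, so $\delta\ge\frac2{21}(n-1)$.
\end{proof}

\subsection{Balanced matrices}
For fundamental $T$, we first arrange that $\cA$ is nearly cyclic.

\begin{lem}\label{l:cyclic}
Let $T\in\cN_n$ be reduced and fundamental, and let $1\le j\le n-1$. There is $U\in\GL_n(\Z)$, with entries $\ll(\det T)^\eps$, such that the upper left $j\times j$ corner $M$ of $T[U]$ has the following property: the largest elementary divisor of $2M$ is $\gg\det M$.
\end{lem}

\begin{proof}
We take $U$ lower triangular unipotent, with columns $v_1,\dots,v_n$. Let $\Delta_i$ be the leading principal minor of $2T[U]$ of size $i$, with $\Delta_0=1$. The product of the $j-1$ smallest elementary divisors of $2M$ divides both $\Delta_{j-1}$ and $\Delta_j$. So it suffices to make $\gcd(\Delta_{j-1},\Delta_j)$ bounded. Put $p_0=4\cdot3^n$.

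Let $p\le p_0$. The matrix $2T$ lies in the compact set of symmetric matrices over $\Z_p$ whose determinant has valuation at most $3$. For each matrix in this set, $\Delta_j$ is a non-zero polynomial in $U$, since a generic subspace is non-degenerate. By compactness there are a modulus $q\ll_n1$, composed of primes $p\le p_0$, and a class of $U$ modulo $q$ on which $\Delta_j$ has valuation $O_n(1)$ at all these primes. We keep $U$ in this class.

We now choose $v_1,\dots,v_j$ in turn, so that no prime $p>p_0$ divides both $\Delta_i$ and $W_i=\Delta_{i-1}\det(2T)$. Given the earlier columns, $\Delta_i$ is a polynomial of degree at most $2$ in the free entries $x_{i+1},\dots,x_n$ of $v_i$. We claim that it is non-zero modulo each prime $p>p_0$ dividing $W_i$.

If $p\nmid\Delta_{i-1}$, then $\Delta_i/\Delta_{i-1}$ is the value at $(1,x_{i+1},\dots,x_n)$ of a Schur complement. This has rank at least $n-i\ge1$ modulo $p$, because $2T$ has rank at least $n-1$. If $p\mid\Delta_{i-1}$, then $p\nmid\Delta_{i-2}\det(2T)$ by the previous step. So the span of $v_1,\dots,v_{i-1}$ modulo $p$ has a one-dimensional radical, spanned by $w$ say, and $\Delta_i$ is a unit times $(w^tTv_i)^2$. The linear form $w^tT$ is non-zero and vanishes on $v_1,\dots,v_{i-1}$. So it does not vanish on the span of the last $n-i+1$ standard basis vectors. This proves the claim.

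Substitute $x_a=x_a^0+qt^{3^a}$, where $0\le x_a^0<q$ are the prescribed residues. Then $\Delta_i$ becomes a polynomial in $t$ of degree at most $p_0/2$, still non-zero modulo each of the primes above. Suppose there are $s$ such primes. By inclusion and exclusion, at least $2^{-s}H-p_0^s$ integers $t\in[1,H]$ avoid its roots modulo all of them. Since $W_i\ll(\det T)^{O(1)}$, we have $(2p_0)^s\ll(\det T)^\eps$. So there is a suitable $t\ll(\det T)^\eps$. The columns after the $j$-th can be taken bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bal}]
Let $T$ be reduced and balanced. Then $\Xi\asymp1$ in \eqref{e:reduced}, so \eqref{e:saving} holds with $\delta=(b_j+\theta)/2n$.

(1) For $n=2$ use the table above. For $n\ge3$ let $j$ be the integer nearest to $\frac{4n}7$, so that $|j-\frac{4n}7|\le\frac37$. We have
\[
\theta=\frac{gj}2-\max_{0\le m\le g}\frac{m(j-1-m)}2\ge\frac{gj}2-\frac{(j-1)^2}8 .
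\]
Together with \eqref{e:blower}, this gives
\[
b_j+\theta\ge\frac{17}{84}n^2-\frac78\Big(j-\frac{4n}7\Big)^2-\frac n{12}-\frac18\ge\frac{17}{84}n^2-\frac n{12}-\frac27\ge\frac{17}{84}n(n-1).
\]

(2) Take $g=\lfloor n/2\rfloor$, so that $j\le g+1$. Replace $T$ by the matrix $T[U]$ of Lemma \ref{l:cyclic}, which does not change $A(T)$. Its eigenvalues are all $(\det T)^{1/n+O(\eps)}$ up to constants. So the same is true of $X$, $(\det M)^{1/j}$ and $(\det S)^{1/g}$. The group $\cA$ has an element of order $\gg\det M$, so \eqref{e:master} holds with $\theta=\frac{gj}2$. We again obtain $\delta=(b_j+\theta)/2n$, and now
\[
b_j+\theta\ge\frac{n(n-2)}6+\frac{g(2j-g+1)}4\ge\frac{n(n-2)}6+\frac{n(n+2)}{16}>\frac{11}{48}n(n-1).\qedhere
\]
\end{proof}

\subsection{The limit imposed by Ikeda lifts}
We close with the upper limit quoted in the introduction. It is an instance of the familiar principle that bounds for Fourier coefficients imply bounds for Hecke eigenvalues.

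\begin{prop}\label{p:ikeda}
Let $n$ be even, and let $F\in S_k(\Gamma_n)$ be an Ikeda lift. If \eqref{e:saving} holds for all $T$, then $\delta\le\frac{n+2}8$.
\end{prop}

\begin{proof}
Let $F$ be the lift of an elliptic eigenform $f$, with Satake parameters $\alpha^{\pm1}$ of modulus one at $p$. Choose $p$ so that $\sqrt p$ is not in the Hecke field of $f$. Then $\alpha^2\ne1$. By \cite{Ik}, the Satake parameters $\beta_1,\dots,\beta_n$ of $F$ can be taken to be $\alpha^{\pm1}p^{i-1/2}$ for $1\le i\le\frac n2$.

The forms $F_m=p^{-mnk/2}\sum_Ta(p^mT)e(\tr TZ)$ lie in the finite-dimensional space $S_k(\Gamma_0^{(n)}(p))$. So \eqref{e:saving} gives $\langle F_m,F\rangle\ll_p p^{-mn(\delta-\eps)}$. Now $F_m$ is the average of the unitarily normalized translates of $F$ by $\left(\begin{smallmatrix}1&B\\0&p^m\end{smallmatrix}\right)$, with $B$ symmetric modulo $p^m$. Hence $\langle F_m,F\rangle/\langle F,F\rangle$ is the spherical function of $F$ at $\operatorname{diag}(1_n,p^m1_n)$.

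By Macdonald's formula \cite{Mac}, this value is $p^{-mn(n+1)/4}$ times a fixed linear combination of the $m$-th powers of the spinor parameters $(\beta_1^{\pm1}\cdots\beta_n^{\pm1})^{1/2}$. Exactly one of these has the largest modulus, which is $p^{n^2/8}$. Its coefficient is a positive multiple of
\[
\prod_a\frac{1-p^{-1}\beta_a^{-1}}{1-\beta_a^{-1}}\prod_{a<b}\frac{1-p^{-1}(\beta_a\beta_b)^{-1}}{1-(\beta_a\beta_b)^{-1}},
\]
which is non-zero because all $|\beta_a|>1$. So $|\langle F_m,F\rangle|\gg_p p^{-mn(n+2)/8}$ for large $m$, and the result follows.
\end{proof}

\end{document}
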